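\documentclass{amsart}
\usepackage{amssymb}
\usepackage[bookmarksnumbered,colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Plurisubharmonic Exhaustions in Projective Manifolds]{Pseudoconvex Domains without Plurisubharmonic Exhaustions in Projective Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

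\begin{abstract}
For a relatively compact pseudoconvex domain with smooth boundary in a K\"ahler manifold, we consider the problem of finding a plurisubharmonic exhaustion function. We will show that no such function need exist, even when the boundary is real-analytic and the ambient manifold is a rational projective manifold, in every dimension $n\geq 3$. These domains cannot be exhausted by pseudoconvex domains, and the Kodaira-Nakano vanishing theorem fails on them for every ample line bundle, although Oka's Lemma holds with an arbitrarily small loss. For $n\geq 4$ we also obtain examples that contain no compact curves. The obstruction is the class of D'Angelo's one-form on a nodal curve in the boundary.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a complex manifold of dimension $n\geq 2$ with a Hermitian form $\omega$, and let $\Omega\subset M$ be a relatively compact pseudoconvex domain with smooth boundary. We say that $\Omega$ is \emph{weakly $1$-complete} if it carries a smooth plurisubharmonic exhaustion function. In $\C^n$, Oka's Lemma produces such a function from the distance to the boundary. On a general manifold, a defining function $\rho$ only satisfies
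\begin{equation}
\label{eq:Oka}
  i\ddbar(-\log(-\rho))\geq C\omega
\end{equation}
for some constant $C$ which may be negative. Grauert's examples \cite{Gra63} show that $\Omega$ need not be holomorphically convex. They are weakly $1$-complete, however, so weak $1$-completeness is the natural conclusion to seek in the Levi problem on manifolds.

A plurisubharmonic exhaustion is known to exist when $M=\CP^n$ \cite{Tak64}, when $M$ is K\"ahler with non-negative holomorphic bisectional curvature (\cite{Ele75} and \cite{GrWu78}), when $M$ is infinitesimally homogeneous \cite{Hir74}, and when $\partial\Omega$ supports no Levi current \cite{Sib18}. In 1982, Diederich and Forn{\ae}ss \cite{DiFo82} found a pseudoconvex domain with real-analytic boundary that cannot be exhausted by pseudoconvex domains. It is a disc bundle over a Hopf manifold, so the ambient manifold is not K\"ahler. Diederich and Ohsawa \cite{DiOh85} then proved that every locally trivial disc bundle over a compact K\"ahler manifold is weakly $1$-complete. See \cite{Seo22} and \cite{ALS26} for recent work with other fibers, and \cite{Ohs18} for the surrounding theory. These results leave the following problem:
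\begin{quote}
\emph{If $M$ is K\"ahler, must $\Omega$ be weakly $1$-complete?}
\end{quote}
Some regularity of the boundary is essential here, as the complement of an exceptional divisor shows. To the best of our knowledge, the problem has remained open even for real-analytic boundaries in projective manifolds. Our goal is to answer it in the negative.

Our starting point is Harrington's description \cite{Har22} of \eqref{eq:Oka} in terms of the complex normal bundle of $\partial\Omega$. Let $N_\rho$ be a $(1,0)$ vector field with $N_\rho\rho=1$. D'Angelo's real one-form $\alpha_\rho$ (see \cite{DAn87} and \cite{BoSt93}) and the associated two-form $\beta_\rho$ are given by
\[
  \alpha_\rho(Z)=\ddbar\rho(Z,\bar N_\rho)\quad\text{and}\quad\beta_\rho=-\frac{i}{2}(\partial\alpha_\rho-\dbar\alpha_\rho).
\]
Building on work of Liu \cite{Liu19} and Yum \cite{Yum21}, Harrington shows that a defining function satisfying \eqref{eq:Oka} near $\partial\Omega$ for some $C>0$ exists precisely when, for some $C>0$, there is a function $h$ with
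\begin{equation}
\label{eq:boundary}
  -i\beta_\rho(Z,\bar Z)+\ddbar h(Z,\bar Z)\geq C|Z|^2
\end{equation}
on the null-space of the Levi-form. He also uses Hodge theory to show that $\beta_\rho$ is $\ddbar$-exact on any compact K\"ahler submanifold of $\partial\Omega$. On such a submanifold \eqref{eq:boundary} can therefore be solved with $C=0$, and this is what rules out the Hopf example. We will exploit the fact that this Hodge-theoretic step fails on a \emph{singular} curve, no matter how good the ambient manifold is. On a nodal curve, $\alpha_\rho$ can have a period that no harmonic form accounts for. Then \eqref{eq:boundary} has no solution with $C=0$, and we will see that the same period can obstruct every plurisubharmonic exhaustion.

An open set $\Omega'\subset M$ is \emph{locally pseudoconvex} if each point of $M$ has a neighborhood whose intersection with $\Omega'$ is Stein or empty. Our first main result is the following:
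\begin{thm}
\label{thm:main}
  For every $n\geq 3$ there exist a rational projective manifold $M$ of dimension $n$, a domain $\Omega\subset M$, and a compact set $K\subset\Omega$ such that
  \begin{enumerate}
    \item $\partial\Omega$ is connected, real-analytic, and pseudoconvex, and it is strictly pseudoconvex outside a divisor of $M$, and
    \item there is no locally pseudoconvex open set $\Omega'$ with $K\subset\Omega'\subset\subset\Omega$.
  \end{enumerate}
  When $n=3$, $M$ is a $\CP^1$-bundle over the blow-up of $\CP^2$ at ten points.
\end{thm}

\begin{cor}
\label{cor:exhaustion}
  The domain in Theorem \ref{thm:main} has no upper semicontinuous exhaustion function that is plurisubharmonic outside a compact set. In particular, it is not weakly $1$-complete.
\end{cor}

The dimension in Theorem \ref{thm:main} cannot be lowered. Indeed, a relatively compact pseudoconvex domain in a complex surface is holomorphically convex if its boundary is connected, real-analytic, and strictly pseudoconvex at one point \cite{DiOh82}.

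Nakano's vanishing theorem \cite{Nak74} states that if $W$ is a weakly $1$-complete manifold with canonical bundle $K_W$ and $A$ is a positive line bundle on $W$, then
\begin{equation}
\label{eq:Nakano}
  H^q(W,K_W\otimes A)=0\text{ for all }q\geq 1.
\end{equation}
Our next result shows that our domain misses Oka's Lemma by an arbitrarily small amount, and yet loses this consequence of it completely.
\begin{thm}
\label{thm:vanishing}
  The domain in Theorem \ref{thm:main} can be chosen to have the following additional properties.
  \begin{enumerate}
    \item For every K\"ahler form $\omega$ on $M$ and every $\epsilon>0$, there is a smooth defining function $\rho_\epsilon$ such that $i\ddbar(-\log(-\rho_\epsilon))\geq-\epsilon\omega$ on $\Omega$.
    \item For every ample line bundle $A$ on $M$, the space $H^1(\Omega,K_M\otimes A)$ is infinite-dimensional.
  \end{enumerate}
\end{thm}

The domain in Theorem \ref{thm:main} contains an infinite connected chain of rational curves. One might hope that the problem has a positive answer once compact curves are excluded. Our last result shows that it does not.
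\begin{thm}
\label{thm:no_curves}
  For every $n\geq 4$ there exist a projective manifold $M$ of dimension $n$ and a pseudoconvex domain $\Omega\subset M$ with connected real-analytic boundary such that $\Omega$ contains no compact analytic set of positive dimension and satisfies (2) of Theorem \ref{thm:main} for some compact $K\subset\Omega$. In particular, $\Omega$ is not weakly $1$-complete.
\end{thm}

Several ingredients of the construction have earlier sources. Disc bundles with dilations as monodromy come from \cite{DiFo82}. Infinite chains of compact curves are known as Nori strings, and they are a familiar obstruction to holomorphic convexity of covering spaces (see \cite{Nap90} and \cite{Col93}). Their effect on the cohomology of coverings of $1$-convex surfaces is studied in \cite{CoJo14}. Cycles of rational curves also underlie the counterexample of Coeur\'e and Loeb \cite{CoLo85} to the Serre problem (see \cite{Zaf01}). Non-unitary flat line bundles on nodal curves appear in the work of Ueda \cite{Ued91} and Koike \cite{Koi17}. Shrinking the fibers of a disc bundle in order to close up a domain is the device behind the worm domain \cite{DiFo77}. Our contribution is to combine these into a relatively compact domain with smooth pseudoconvex boundary in a projective manifold, and to prove the properties stated above.

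Two questions are suggested by our examples and are not answered here.
\begin{question}
  Does (1) of Theorem \ref{thm:vanishing} hold near the boundary of every relatively compact pseudoconvex domain with smooth boundary in a K\"ahler manifold?
\end{question}
\begin{question}
  If such a domain carries a strictly plurisubharmonic function, must it be Stein?
\end{question}

Section \ref{sec:examples} introduces the ball bundles that we use and compares three examples. In Section \ref{sec:flat}, we realize a flat line bundle near a nodal curve as an algebraic line bundle. The domains are constructed in Section \ref{sec:Levi}, and their D'Angelo forms are computed in Section \ref{sec:alpha}. Section \ref{sec:subdomains} contains the obstruction to pseudoconvex exhaustions, and Section \ref{sec:sections} contains the obstruction to vanishing theorems. We assemble the proofs of the results above in Section \ref{sec:proofs}. An appendix supplies a standard positivity lemma.

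\section{Examples}
\label{sec:examples}

Let $X$ be a connected complex manifold with universal cover $\tilde X$. We regard a class $a\in H^1(X,\R)$ as a homomorphism $\pi_1(X)\to\R$. Let $L_a$ be the flat line bundle obtained from $\tilde X\times\C$ through the action
\[
  \gamma\cdot(x,v_0)=(\gamma x,e^{-a(\gamma)/2}v_0).
\]
Fix $k\geq 0$ and set $V=L_a\oplus L_a^{-1}\oplus\OO^{\oplus k}$, with flat fiber coordinates $v=(v_0,v_1,v')$. The Hermitian form
\[
  Q(v)=|v'|^2-2\re(v_0\bar v_1)
\]
is well-defined on $V$. In the bundle $\mathbb{P}(V)$ of lines in $V$, we let
\[
  \BB_a=\set{[v]:Q(v)<0}.
\]
In the coordinates $f=v_1/v_0$ and $\zeta=v'/v_0$, the fiber of $\BB_a$ is the Siegel domain
\[
  \HH=\set{(f,\zeta)\in\C\times\C^k:2\re f>|\zeta|^2}.
\]
Thus $\BB_a$ is the quotient of $\tilde X\times\HH$ in which $\gamma$ acts on $\HH$ by $g_{a(\gamma)}$, where
\[
  g_t(f,\zeta)=(e^tf,e^{t/2}\zeta).
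\]

It will be helpful to have a second chart. If $v\neq 0$ and $Q(v)\leq 0$, then $v_0+v_1\neq 0$, so we may normalize $v$ by writing
\begin{equation}
\label{eq:chart}
  v=\left(\frac{1+\xi_1}{\sqrt2},\frac{1-\xi_1}{\sqrt2},\xi'\right),\quad\text{so that}\quad Q(v)=|\xi|^2-1.
\end{equation}
A Hermitian metric on $L_a$ has the form $e^\psi|v_0|^2$, where $\psi$ is a function on $\tilde X$ with $\psi\circ\gamma=\psi+a(\gamma)$. In other words, $d\psi$ represents $a$. Such a metric induces the norm
\begin{equation}
\label{eq:norm}
  \norm{v}^2=e^{\psi}|v_0|^2+e^{-\psi}|v_1|^2+|v'|^2
\end{equation}
on $V$, and $Q/\norm{v}^2$ is a defining function for $\BB_a$.

Suppose first that $X$ is a compact K\"ahler manifold. Hodge theory lets us take $\psi$ to be pluriharmonic. Then both terms on the right-hand side of
\[
  -\log\left(-Q/\norm{v}^2\right)=-\log(1-|\xi|^2)+\log\norm{v}^2
\]
are plurisubharmonic, so $\BB_a$ is weakly $1$-complete. This is the simplest case of the theorem in \cite{DiOh85}.

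Next, let $X$ be the Hopf surface $(\C^2\setminus\{0\})/(z\sim 2z)$ and let $a\neq 0$. A plurisubharmonic function on $\BB_a$ restricts to a plurisubharmonic function on each leaf $(\C^2\setminus\{0\})\times\{(f,\zeta)\}$, so it is bounded above near the puncture. The leaf tends to $\partial\BB_a$ at the puncture, so the function is not an exhaustion. This is the mechanism of \cite{DiFo82}.

Finally, the same construction makes sense over the nodal curve $D=\CP^1/(0\sim\infty)$, whose fundamental group is $\Z$. When $a\neq 0$, each leaf is an infinite chain of rational curves that tends to the boundary in both directions. Plurisubharmonic functions are constant on these chains, so again none is an exhaustion. This time the base is projective, but it is singular. We will thicken $D$ to a smooth surface in which it has negative self-intersection, and use this negativity to close up the bundle.

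\section{Flat Line Bundles near a Nodal Curve}
\label{sec:flat}

In this section, $S$ is a smooth projective surface and $D\subset S$ is a reduced irreducible curve of arithmetic genus $p_a$. Since $D$ is a deformation retract of a neighborhood, each class $a\in H^1(D,\R)$ extends to that neighborhood, and $L_a$ is defined there.

Suppose that $D^2<0$. By Lemma \ref{lem:positivity}, the bundle $\OO(-D)$ has a real-analytic metric whose curvature is positive near $D$. Let $\varphi$ be the squared norm of the canonical section of $\OO(D)$ in the dual metric. Then $\varphi\geq 0$ is real-analytic on $S$ and vanishes exactly on $D$. Near each point of $D$, we have
\begin{equation}
\label{eq:phi}
  \varphi=|s|^2e^{\eta},
\end{equation}
where $s$ is a local equation for $D$ and $\eta$ is strictly plurisubharmonic. We will repeatedly use the inequality
\begin{equation}
\label{eq:basic}
\begin{split}
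  \ddbar(|G|^2e^\chi)(Z,\bar Z)&=e^\chi\left(|ZG+(Z\chi)G|^2+|G|^2\ddbar\chi(Z,\bar Z)\right)\\
  &\geq|G|^2e^\chi\,\ddbar\chi(Z,\bar Z),
\end{split}
\end{equation}
which holds for any holomorphic vector-valued $G$ and real-valued $\chi$. It shows that $\varphi$ is plurisubharmonic on a neighborhood of $D$, and strictly so away from $D$. The sets $\set{\varphi<c}$ form a neighborhood basis for $D$. For small $c$ they are weakly $1$-complete, with exhaustion $-\log(c-\varphi)$.

\begin{lem}
\label{lem:trivial}
  Suppose that $-D^2>\max\set{0,2p_a-2}$. If $B$ is a holomorphic line bundle on a neighborhood of $D$ and $B|_D$ is trivial, then $B$ is trivial on a smaller neighborhood of $D$.
\end{lem}

\begin{proof}
  Let $W_0=\set{\varphi<c}$, with $c$ so small that $B$ is defined and $\OO(-D)$ is positive on a neighborhood of $\overline{W_0}$. For large $j$, the bundle $B(-jD)\otimes K_S^{-1}$ is positive on $W_0$, so \eqref{eq:Nakano} gives $H^1(W_0,B(-jD))=0$.

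  For every $j\geq 1$, the degree of $B(-jD)|_D$ is $-jD^2>2p_a-2$, and hence $H^1(D,B(-jD))=0$. The exact sequences
  \[
    0\to B(-(j+1)D)\to B(-jD)\to B(-jD)|_D\to 0
  \]
  and downward induction on $j$ now give $H^1(W_0,B(-D))=0$. A nowhere vanishing section of $B|_D$ therefore extends to $W_0$, and the extension has no zeros near $D$.
\end{proof}

\begin{prop}
\label{prop:algebraic}
  Let $D_0$ be a reduced irreducible curve in a smooth projective surface $S_0$, and let $a\in H^1(D_0,\R)$. There exist a blow-up $S$ of $S_0$ at finitely many smooth points of $D_0$ and a holomorphic line bundle $L$ on $S$ such that the strict transform $D\cong D_0$ satisfies $D^2<0$, and $L\cong L_a$ on a neighborhood of $D$. If $D_0\subset\CP^2$ is a nodal cubic, then ten points suffice and $D^2=-1$.
\end{prop}

\begin{proof}
  Write $L_a|_{D_0}$ as a quotient of two very ample line bundles and take generic hyperplane sections. This gives
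  \[
    L_a|_{D_0}\cong\OO\left(\sum x_j-\sum y_j\right),
  \]
  where the $x_j$ and $y_j$ are distinct smooth points of $D_0$. Blow up these points, together with enough other smooth points of $D_0$ to make $-D^2>\max\set{0,2p_a-2}$. Let $E_x$ denote the exceptional curve over $x$, and set $L=\OO(\sum E_{x_j}-\sum E_{y_j})$. Then $L\otimes L_a^{-1}$ is trivial on $D$, so it is trivial near $D$ by Lemma \ref{lem:trivial}.

  On a nodal cubic, every line bundle of degree zero has the form $\OO(x-y)$ for smooth points $x$ and $y$. Here $p_a=1$ and $D_0^2=9$, so it suffices to blow up ten distinct smooth points that include $x$ and $y$.
\end{proof}

\section{Levi-forms of Truncated Ball Bundles}
\label{sec:Levi}

We now fix the following data. Let $S$, $D$, $a$, and $L$ be as in Proposition \ref{prop:algebraic}. Let $T$ be either a point or an elliptic curve, and let $b\in H^1(T,\R)$. Let $\mathcal{L}$ be the tensor product of the pullbacks of $L$ and $L_b$ to $S\times T$. For $k\geq 0$, set
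\begin{equation}
\label{eq:M}
  M=\mathbb{P}\left(\mathcal{L}\oplus\mathcal{L}^{-1}\oplus\OO^{\oplus k}\right),
\end{equation}
and let $\pi:M\to S$ be the projection. Then $M$ is a projective manifold of dimension $3+k+\dim T$.

Choose a connected neighborhood $U$ of $D$ such that $L\cong L_a$ and $\OO(-D)$ is positive on a neighborhood of $\overline U$. Over $U\times T$, the manifold $M$ is the flat projective bundle of Section \ref{sec:examples} for the class $a+b$. In particular, it contains the ball bundle $\BB=\BB_{a+b}$. Give $L$ a real-analytic metric on $S$, and give $L_b$ the metric defined by the harmonic representative of $b$. In \eqref{eq:norm} we then have $\psi=\psi_S+\psi_T$, where $\ddbar\psi_T=0$ and $i\ddbar\psi_S$ is a globally defined form on $S$. Fix an integer $m\geq 1$ so large that
\begin{equation}
\label{eq:m}
  m\eta+\psi_S\text{ and }m\eta-\psi_S\text{ are strictly plurisubharmonic on }U.
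\end{equation}
Fix a regular value $c>0$ of $\varphi$ such that $\set{\varphi\leq c}\subset U$, and let $W$ be the component of $\set{\varphi<c}$ containing $D$. With $\Phi=(\varphi/c)^m\circ\pi$, we define
\begin{equation}
\label{eq:Omega}
  \rho=\frac{Q(v)}{\norm{v}^2}+\Phi\quad\text{and}\quad\Omega=\set{\rho<0}\cap\pi^{-1}(W).
\end{equation}
Note that $\Omega\subset\BB$, and that $\Omega$ and $\BB$ coincide over $D$.

\begin{prop}
\label{prop:Levi}
  The set $\Omega$ is a relatively compact domain in $\pi^{-1}(U)$ with connected, real-analytic, pseudoconvex boundary, and $\rho$ is a defining function for $\Omega$ on a neighborhood of $\overline\Omega$. If $T$ is a point, then $\partial\Omega$ is strictly pseudoconvex outside $\pi^{-1}(D)$.
\end{prop}

\begin{proof}
  With respect to the norm \eqref{eq:norm}, the form $Q$ has eigenvalues $-1,1,\ldots,1$. On each fiber of $M\to S\times T$, the function $Q/\norm{v}^2$ therefore has only the critical values $\pm 1$, and it attains the value $-1$ at a single point. Hence the fiber of $\set{\rho\leq 0}$ is a closed ball where $\Phi<1$, a point where $\Phi=1$, and empty where $\Phi>1$.

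  Consider a zero of $\rho$ over $\overline W$. If $\Phi<1$ there, then $\rho$ has a non-zero derivative along the fiber. If $\Phi=1$, then $Q/\norm{v}^2$ is at its global minimum, so $d\rho=d\Phi$, which is non-zero because $c$ is a regular value. Thus $\rho$ is a real-analytic defining function. The sets $\Omega$ and $\partial\Omega$ are connected, since they lie over the connected sets $W\times T$ and $\overline W\times T$ with connected fibers.

  To compute the Levi-form, we use local flat coordinates and the chart \eqref{eq:chart}. In this chart, $\Omega$ has the defining function
  \begin{equation}
  \label{eq:r}
    r=\norm{v}^2\rho=|\xi|^2-1+\Phi e^{\psi}|v_0|^2+\Phi e^{-\psi}|v_1|^2+\Phi|v'|^2.
  \end{equation}
  By \eqref{eq:phi}, each of the last three terms has the form $|G|^2e^\chi$, where $G$ is holomorphic and $\chi$ is $m\eta+\psi$, $m\eta-\psi$, or $m\eta$. Hence \eqref{eq:basic} and \eqref{eq:m} give a constant $c_1>0$ such that
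  \begin{equation}
  \label{eq:Levi}
    \ddbar r(Z,\bar Z)\geq|Z\xi|^2+c_1\Phi\norm{v}^2|\pi_*Z|^2
  \end{equation}
  for all $(1,0)$ vectors $Z$. In particular, $r$ is plurisubharmonic and $\partial\Omega$ is pseudoconvex. If $T$ is a point, the right-hand side of \eqref{eq:Levi} is positive definite wherever $\Phi>0$.
\end{proof}

We next show that the loss in Oka's Lemma can be made as small as we like.
\begin{prop}
\label{prop:Oka}
  Suppose that $T$ is a point, and let $\omega$ be a K\"ahler form on $M$. For every $\epsilon>0$ there is a smooth defining function $\rho_\epsilon$ for $\Omega$ such that $i\ddbar(-\log(-\rho_\epsilon))\geq-\epsilon\omega$ on $\Omega$.
\end{prop}

\begin{proof}
  Let $A_S$ be an ample line bundle on $S$ with positive curvature form $\omega_S$, and let $j\geq 1$. Since $L\cdot D=0$, the bundles $L^{\mp j}\otimes A_S$ have positive degree on $D$. By Lemma \ref{lem:positivity}, there are metrics $e^{\psi_+}|v_0|^2$ on $L$ and $e^{\psi_-}|v_1|^2$ on $L^{-1}$ such that
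  \[
    i\ddbar\psi_\pm\geq-j^{-1}\omega_S
  \]
  near $D$. After adding a large multiple of $\varphi$ to $\psi_\pm$, we may assume that this holds on $\overline W$. Set
  \[
    \norm{v}_j^2=e^{\psi_+}|v_0|^2+e^{\psi_-}|v_1|^2+|v'|^2\quad\text{and}\quad\rho_\epsilon=\rho\,\frac{\norm{v}^2}{\norm{v}_j^2}.
  \]
  In the chart \eqref{eq:chart}, we have
  \[
    -\log(-\rho_\epsilon)=-\log(-r)+\log\norm{v}_j^2.
  \]
  The first term is plurisubharmonic by \eqref{eq:Levi}. If we add a local potential of $j^{-1}\omega_S$ to the second term, we obtain the logarithm of a sum of exponentials of plurisubharmonic functions, which is plurisubharmonic. Hence $i\ddbar(-\log(-\rho_\epsilon))\geq-j^{-1}\pi^*\omega_S$, and it suffices to take $j$ large.
\end{proof}

\section{The One-Form \texorpdfstring{$\alpha$}{alpha} on a Nodal Curve}
\label{sec:alpha}

From now on, we assume that the only singularity of $D$ is a single node. Let $\nu:\Sigma\to D$ be the normalization, and let $p,q\in\Sigma$ be the preimages of the node. Let $\vartheta_a$ be the harmonic one-form on $\Sigma$ that represents $\nu^*a$. A path $\sigma$ in $\Sigma$ from $p$ to $q$ projects to a loop in $D$, and we define
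\begin{equation}
\label{eq:kappa}
  \kappa(a)=a(\nu\circ\sigma)-\int_\sigma\vartheta_a.
\end{equation}
This does not depend on $\sigma$, because $\nu^*a$ and $\vartheta_a$ have the same periods. Since $D$ has the homotopy type of $\Sigma\vee S^1$, the map $a\mapsto(\nu^*a,\kappa(a))$ is an isomorphism from $H^1(D,\R)$ to $H^1(\Sigma,\R)\oplus\R$.

The next proposition identifies $\kappa(a)$ as the obstruction to \eqref{eq:boundary} with $C=0$.
\begin{prop}
\label{prop:alpha}
  Suppose that $T$ is a point. The section $\set{v_1=0,\ v'=0}$ over $D$ is a copy $D'$ of $D$ in $\partial\Omega$. Along $D'$ we have $\alpha_\rho=-d\psi$, which represents $-a$, and $\beta_\rho=i\ddbar\psi$. There is a continuous function $h$ on $D'$, smooth on $\Sigma$, that satisfies \eqref{eq:boundary} along $D'$ with $C=0$ if and only if $\kappa(a)=0$.
\end{prop}

\begin{proof}
  Near $D'$, we may write $\rho=e^{-\psi}r_0$ modulo terms that vanish to third order on $D'$, where
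  \[
    r_0=|\zeta|^2-2\re f+\Phi e^\psi.
  \]
  The function $r_0$ is plurisubharmonic and vanishes on $D'$, so $\ddbar r_0(Z,\cdot)=0$ whenever $Z$ is tangent to $D'$. For such $Z$ we obtain $\alpha_\rho(Z)=-(Z\psi)\bar N_\rho\rho=-Z\psi$, and the formula for $\beta_\rho$ follows.

  Let $u$ be a primitive of $\vartheta_a$ on the universal cover of $\Sigma$. Then $\psi-u$ is a function on $\Sigma$, and its value at $q$ exceeds its value at $p$ by $\kappa(a)$. The inequality \eqref{eq:boundary} with $C=0$ says that $\psi-u+h$ is subharmonic on $\Sigma$, and hence constant. A function $h$ with this property and with $h(p)=h(q)$ exists exactly when $\kappa(a)=0$.
\end{proof}

To pass from defining functions to arbitrary exhaustions, we need to see how $\kappa(a)$ affects the interior of $\Omega$. Let $Y=\Sigma\times T$, and let $\vartheta$ be the harmonic one-form on $Y$ that represents $\nu^*a+b$. Let $u$ be a primitive of $\vartheta$ on the universal cover $\tilde Y$. The pullback of $\BB$ to $\tilde Y$ is $\tilde Y\times\HH$, and the map $(y,F)\mapsto(y,g_{u(y)}F)$ descends to a real-analytic map
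\[
  \Psi:Y\times\HH\to\Omega
\]
with image $\Omega\cap\pi^{-1}(D)$.

\begin{lem}
\label{lem:gluing}
  The map $\Psi$ has the following properties.
  \begin{enumerate}
    \item $\Psi((p,x),F)=\Psi((q,x),g_{\kappa(a)}F)$ for all $x\in T$ and $F\in\HH$.
    \item If $e:\C\to Y$ is holomorphic and $e^*\vartheta=0$, then $(z,F)\mapsto\Psi(e(z),F)$ is holomorphic on $\C\times\HH$.
    \item For fixed $y$ and $F$, the point $\Psi(y,g_tF)$ tends to $\partial\Omega$ as $t\to\infty$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Lift the path $\sigma\times\{x\}$ to a path in $\tilde Y$ from $y$ to $y'$. In the universal cover of $U\times T$, the image of $y'$ is the translate of the image of $y$ by the loop $\gamma=\nu\circ\sigma$. By \eqref{eq:kappa}, $a(\gamma)=u(y')-u(y)+\kappa(a)$. Hence $(y,g_{u(y)}F)$ is identified with $(y',g_{u(y')}g_{\kappa(a)}F)$, which proves (1). For (2), we note that $u$ is constant along any lift of $e$. Finally, $g_tF$ leaves every compact subset of $\HH$ as $t\to\infty$, which gives (3).
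\end{proof}

\section{Pseudoconvex Subdomains}
\label{sec:subdomains}

\begin{prop}
\label{prop:obstruction}
  Suppose that $\kappa(a)>0$, and that every point of $Y$ lies on a holomorphic curve $e:\C\to Y$ with dense image such that $e^*\vartheta=0$. Let
  \[
    K=\set{\Psi(y,(e^t,0)):y\in Y,\ 0\leq t\leq\kappa(a)}.
  \]
  Then no locally pseudoconvex open set $\Omega'$ satisfies $K\subset\Omega'\subset\subset\Omega$.
\end{prop}

\begin{proof}
  Suppose that $\Omega'$ is such a set. Let $\mathbb{H}=\set{f\in\C:\re f>0}$, and define
  \[
    \Omega''=\set{(y,f)\in Y\times\mathbb{H}:\Psi(y,(f,0))\in\Omega'}
  \]
  and
  \[
    I=\set{t\in\R:Y\times\{e^t\}\subset\Omega''}.
  \]
  Since $Y$ is compact, $I$ is open, and it contains $[0,\kappa(a)]$ by hypothesis.

  Fix $t_1\in I$. For $y\in Y$, let $R(y)$ be the radius of the largest open disc $\Delta\subset\mathbb{H}$ centered at $e^{t_1}$ such that $\{y\}\times\Delta\subset\Omega''$. We claim that $R$ is constant. The function $R$ is positive and lower semicontinuous, so it has a positive minimum on $Y$. Let $e:\C\to Y$ be one of the curves in the statement. By (2) of Lemma \ref{lem:gluing}, the set
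  \[
    \set{(z,f)\in\C\times\mathbb{H}:(e(z),f)\in\Omega''}
  \]
  is the preimage of $\Omega'$ under a holomorphic map. It is therefore locally pseudoconvex in $\C\times\mathbb{H}$, and hence pseudoconvex. By Hartogs' theorem on the boundary distance in a fixed direction, $-\log(R\circ e)$ is subharmonic on $\C$. It is also bounded above, so it is constant. Now any $y\in Y$ is a limit of points on the curve through any other $y'\in Y$, so lower semicontinuity gives $R(y)\leq R(y')$. By symmetry, this proves the claim.

  Let $t_+$ be the right endpoint of the component of $I$ that contains $[0,\kappa(a)]$, and suppose that $t_+$ is finite. Then $t_+-\kappa(a)\in I$. By (1) of Lemma \ref{lem:gluing}, $\Omega''$ contains the point $(y_0,e^{t_+})$, where $y_0=(q,x)$ for any $x\in T$. Since $\Omega''$ is open, we may choose $t_1\in I$ so close to $t_+$ that
  \[
    R(y_0)>|e^{t_+}-e^{t_1}|.
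  \]
  As $R$ is constant, it follows that $t_+\in I$. This is impossible, because $I$ is open.

  Hence $[0,\infty)\subset I$. By (3) of Lemma \ref{lem:gluing}, $\Omega'$ is not relatively compact in $\Omega$, which is a contradiction.
\end{proof}

\section{Sections along an Infinite Chain}
\label{sec:sections}

In this section, we assume that $T$ is a point, $\Sigma=\CP^1$, $D^2=-1$, and $\kappa(a)=1$. We take $p=0$ and $q=\infty$. Here $\vartheta=0$, so $\Psi$ is holomorphic. It is the normalization of the divisor
\[
  \Omega_D=\Omega\cap\pi^{-1}(D),
\]
which has normal crossings and is obtained from $\CP^1\times\HH$ by identifying $(0,F)$ with $(\infty,g_1F)$. We will see that sections on $\Omega_D$ can grow arbitrarily fast along a chain of curves, while sections on $\Omega$ cannot.

\begin{prop}
\label{prop:sections}
  Let $B$ be a holomorphic line bundle on $\Omega$ that has degree $d\geq 1$ on the curves $\Psi(\CP^1\times\{F\})$. Then the restriction map $H^0(\Omega,B)\to H^0(\Omega_D,B)$ has an infinite-dimensional cokernel.
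\end{prop}

\begin{proof}
  Fix $F_0\in\HH$, and set $F_j=g_jF_0$ and $x_j=\Psi(0,F_j)$ for $j\in\Z$. Fix a Hermitian metric on $B$.

  We first show that a section on $\Omega_D$ can take arbitrary values at the points $x_j$. Since $\HH$ is Stein and contractible, $\Psi^*B$ is the pullback of $\OO_{\CP^1}(d)$. Its sections are the polynomials $\sum_{l=0}^d\lambda_l(F)z^l$ with coefficients holomorphic on $\HH$. Such a section descends to $\Omega_D$ exactly when
  \begin{equation}
  \label{eq:descent}
    \lambda_d(g_1F)=\mu(F)\lambda_0(F),
  \end{equation}
  where $\mu$ is a fixed nowhere vanishing holomorphic function. The sequence $\set{F_j}$ is discrete in $\HH$, so we may prescribe the values $\lambda_0(F_j)$ freely. Since $d\geq 1$, we may then define $\lambda_d$ by \eqref{eq:descent}.

  It now suffices to find a compact set $K_0\subset\Omega$ and constants $c_j>0$ such that
  \begin{equation}
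  \label{eq:growth}
    |\tau(x_j)|\leq c_j\sup_{K_0}|\tau|\text{ for all }j\geq 0\text{ and }\tau\in H^0(\Omega,B).
  \end{equation}
  Indeed, the sequences of size $O(c_j)$ have infinite codimension in the space of all sequences.

  Let $\tilde W\to W$ be the infinite cyclic covering on which $a$ becomes exact. The preimage of $D$ is a chain of smooth rational curves $\set{\Sigma_j}_{j\in\Z}$, in which consecutive curves meet transversely at one point. The pullback of $\OO(D)$ has degree $D^2=-1$ on each curve, so $\Sigma_j^2=-3$. The leaf of $\BB$ through $x_0$ gives a holomorphic map $\iota:\tilde W\to M$. We may number the curves so that $\iota(\Sigma_j)=\Psi(\CP^1\times\{F_j\})$. Then the point $y_j=\Sigma_j\cap\Sigma_{j+1}$ is mapped to $x_j$. Let $W'$ be the component of the open set $\iota^{-1}(\Omega)$ that contains the chain.

  Let $\tau\in H^0(\Omega,B)$, and suppose that $\tau(x_j)\neq 0$ for some $j\geq 0$. Then $\iota^*\tau$ is not identically zero on $W'$, so it vanishes to some finite order $m_l\geq 0$ along each $\Sigma_l$, and $m_j=0$. Its leading coefficient along $\Sigma_l$ is a non-zero section of the bundle $(\iota^*B)(-m_l\Sigma_l)|_{\Sigma_l}$, which has degree $d+3m_l$. This section vanishes to order at least $m_{l-1}$ at $y_{l-1}$. Hence
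  \[
    m_{l-1}\leq d+3m_l,
  \]
  and downward induction from $l=j$ gives $m_0\leq 3^jd$. The leading coefficient along $\Sigma_0$ has only $d+3m_0$ zeros, so the multiplicity of $\iota^*\tau$ at the point $y_0$ is at most
  \[
    m_0+(d+3m_0)\leq(4\cdot 3^j+1)d=:n_j.
  \]

  We have shown that $\tau(x_j)=0$ whenever the $n_j$-jet of $\iota^*\tau$ at $y_0$ vanishes. Consequently, $\tau(x_j)$ is a linear function of this jet. The Cauchy estimates on a fixed compact neighborhood of $y_0$ in $W'$ now give \eqref{eq:growth}, with $K_0$ equal to the image of this neighborhood.
\end{proof}

\section{Proofs of the Main Theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let $D_0\subset\CP^2$ be a nodal cubic, and let $a\in H^1(D_0,\R)$ be the class with $\kappa(a)=1$. Let $S$ be the blow-up at ten points given by Proposition \ref{prop:algebraic}. Take $T$ to be a point and $k=n-3$, and define $M$ and $\Omega$ by \eqref{eq:M} and \eqref{eq:Omega}. As a projective bundle over a rational surface, $M$ is rational. Statement (1) is Proposition \ref{prop:Levi}.

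  In this case $Y=\CP^1$ and $\vartheta=0$. Every point of $Y$ lies in an affine chart, which is a dense copy of $\C$. Hence Proposition \ref{prop:obstruction} applies and gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exhaustion}]
  Suppose that $\chi$ is an upper semicontinuous exhaustion function that is plurisubharmonic outside a compact set $K'$. For large $t$, the open set $\set{\chi<t}$ contains $K\cup K'$ and is relatively compact in $\Omega$. It is locally pseudoconvex, since $\chi$ is plurisubharmonic near its boundary. This contradicts (2) of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
  We use the domain constructed in the proof of Theorem \ref{thm:main}. Statement (1) is Proposition \ref{prop:Oka}.

  For (2), set $B=K_M\otimes A\otimes\pi^*\OO(D)$. Since $S$ is obtained by blowing up smooth points of a plane cubic, $K_S\otimes\OO(D)$ is trivial. The vertical tangent bundle of $M$ pulls back to a trivial bundle on each curve $\CP^1\times\{F\}$, because the projective bundle pulls back to a product. Hence $B$ and $A$ have the same degree on these curves, and this degree is positive. The exact sequence
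  \[
    0\to K_M\otimes A\to B\to B|_{\Omega_D}\to 0
  \]
  on $\Omega$ embeds the cokernel of $H^0(\Omega,B)\to H^0(\Omega_D,B)$ in $H^1(\Omega,K_M\otimes A)$. This cokernel is infinite-dimensional by Proposition \ref{prop:sections}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:no_curves}]
  Let $E=\C/\Z[i]$. Embed $E$ in $\CP^3$ as a quartic, and project it generically to a plane quartic with two nodes. Blowing up one node gives a curve $D_0$ in a smooth projective surface $S_0$, with a single node and with normalization $\Sigma=E$. Take $T=E$, and let $z_1$ and $z_2$ denote the coordinates on $\Sigma$ and $T$. Fix $\theta\in\C\setminus\mathbb{Q}(i)$, and choose $a$ and $b$ so that
  \[
    \nu^*a=[\re dz_1],\qquad\kappa(a)=1,\qquad b=[\re(\theta\,dz_2)].
  \]
  Apply Proposition \ref{prop:algebraic}, and define $M$ and $\Omega$ by \eqref{eq:M} and \eqref{eq:Omega} with $k=n-4$. By Proposition \ref{prop:Levi}, $\partial\Omega$ is connected, real-analytic, and pseudoconvex.

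  Here $Y=E\times E$ and $\vartheta=\re(dz_1+\theta\,dz_2)$. The line $\ell=\set{z_1+\theta z_2=0}\subset\C^2$ meets the lattice $\Z[i]^2$ only at the origin. The closure of the image of $\ell$ in $Y$ is a connected closed subgroup that is invariant under multiplication by $i$, so it is a complex subtorus. If it were one-dimensional, then $\ell$ would contain a non-zero lattice point. Hence the image of $\ell$ is dense. The translates of $\ell$ therefore satisfy the hypothesis of Proposition \ref{prop:obstruction}, which gives (2) of Theorem \ref{thm:main}. As in the proof of Corollary \ref{cor:exhaustion}, $\Omega$ is not weakly $1$-complete.

  It remains to exclude compact analytic sets. Since $M$ is projective, it suffices to show that any holomorphic map $\iota:\Gamma\to\Omega$ from a compact Riemann surface is constant. The coordinate $f$ has positive real part on $\BB$, and it is well-defined up to positive constant factors. Hence $\arg f$ is a single-valued pluriharmonic function on $\BB$, and it is constant on $\Gamma$. It follows that $f$ is locally constant on $\Gamma$. Since $f\neq 0$, its monodromy along $\Gamma$ is trivial, so the pullback of $a+b$ to $\Gamma$ vanishes.

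  The function $\varphi$ is plurisubharmonic on $W$ and strictly so off $D$. Hence $\pi\circ\iota$ is either constant or maps onto $D$. In the first case, the pullback of $\re(\theta\,dz_2)$ to $\Gamma$ is harmonic and exact, so it is zero, and the projection of $\Gamma$ to $T$ is constant. In the second case, the projection of $\Gamma$ to $D\times T$ lifts to $Y$, and the same reasoning shows that the pullback of $dz_1+\theta\,dz_2$ is zero. The periods of the map $\Gamma\to Y$ then lie in $\ell\cap\Z[i]^2=\{0\}$. This map therefore lifts to $\C^2$ and is constant, so the second case cannot occur. We conclude that $\iota(\Gamma)$ lies in a single fiber of $\BB$. This fiber is a ball, so $\iota$ is constant.
\end{proof}

\appendix

\section{Positivity near a Singular Curve}

The following is well known (compare Proposition 3.3 in \cite{DePa04}). We include a proof to make clear that the singularities of the curve cause no difficulty.
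\begin{lem}
\label{lem:positivity}
  Let $D$ be a reduced irreducible curve in a smooth projective surface $S$, and let $B$ be a holomorphic line bundle on $S$ with $B\cdot D>0$. Then $B$ has a real-analytic Hermitian metric whose curvature is positive on a neighborhood of $D$.
\end{lem}

\begin{proof}
  For some $j\geq 1$, there are sections $\tau_0,\ldots,\tau_N$ of $B^j|_D$ that embed $D$ in $\CP^N$. Cover $D$ by finitely many open sets in $S$ on which these sections extend holomorphically without common zeros. On each of these sets, we obtain a metric on $B$ with local weight $j^{-1}\log\sum|\tau_l|^2$. Let $s$ be a local equation for $D$. At points of $D$, the complex Hessian of this weight is positive definite on the Zariski tangent space $\ker ds$.

  On an overlap, two such weights differ by a function of the form $\re(s\mu)$ with $\mu$ smooth, and this form is preserved when we multiply by a smooth real-valued function. At points of $D$, we have
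  \[
    \ddbar\re(s\mu)(Z,\bar Z)=\re\left((Zs)(\bar Z\mu)\right),
  \]
  which vanishes on $\ker ds$. Patching with a partition of unity therefore gives a smooth metric on $B$ whose curvature is positive on $\ker ds$ along $D$.

  Now add to the weight a large multiple of the squared norm of the canonical section of $\OO(D)$. Along $D$, the complex Hessian of this squared norm is a positive multiple of $|Zs|^2$. By compactness, the curvature becomes positive in all directions along $D$, and hence near $D$.

  Finally, $B$ has a real-analytic metric because it is a quotient of very ample bundles, and real-analytic functions are dense in $C^2(S)$. We may therefore replace our metric with a real-analytic one that is close to it in the $C^2$ norm.
\end{proof}

\end{document}
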